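# Collisions of arbitrarily many collapsing solitons for the doubly parabolic Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Keller–Segel system on the plane in its original, doubly parabolic form. For every $N\ge2$ and every relaxation time, we prove that there are smooth solutions in which $N$ collapsing stationary states collide and concentrate the mass $8\pi N$ at one point. Such a collision was known for two solitons and for the simplified parabolic-elliptic system, by the work of Collot, Ghoul, Masmoudi and Nguyen. Our result is global. Every datum with $N$-fold symmetry and mass slightly above $8\pi N$ blows up in one of three ways. Two of them are stable, and the third, the collision, separates them. Along a sequence of times the solitons are much closer to each other than the parabolic scale, so the mechanism differs from the parabolic-elliptic one.

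## 1. Introduction

### 1.1. The doubly parabolic Keller–Segel system and the main result

The model of chemotaxis of Keller and Segel [KS] couples two parabolic equations. On $\mathbb R^2$, in scale invariant form, it reads

$$
\begin{cases}\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\\ \tau\,\partial_tv=\Delta v+u,\\ u(0)=u_0\ge0,\quad v(0)=\Phi_{u_0},\end{cases}\qquad \Phi_u=-\frac1{2\pi}\log|\cdot|*u. \tag{1.1}
$$

Here $\tau>0$ is the relaxation time of the chemical $v$, which is initially in equilibrium with the cells. Setting $\tau=0$ gives the parabolic-elliptic system. The mass $M=\int u$ is conserved, and the stationary states, or solitons,

$$U_{\lambda,\xi}(x)=\frac{8\lambda^2}{(\lambda^2+|x-\xi|^2)^2}$$

have mass $8\pi$.

For $\tau=0$, singularities are known in some detail. The mass of a singular point is a multiple of $8\pi$ [Su]. Solutions concentrating one soliton at one or several points are constructed in [RS, BDPM], and the radial dynamics are classified, see [BC] and its references. Seki, Sugiyama and Velázquez [SSV] predicted that several solitons can concentrate at the same point. Collot, Ghoul, Masmoudi and Nguyen [CGMN] proved this for two solitons.

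For $\tau>0$ much less is available. Radial solutions concentrating one soliton were constructed by Herrero and Velázquez [HV] and by Schweyer [Sc], and radial blowup criteria are given in [Mi]. An isolated interior singular point carries at least the mass $8\pi$ [NSS]. To our knowledge, no singularity formed by several solitons was known.

We identify $\mathbb R^2$ with $\mathbb C$ and put $\omega=e^{2i\pi/N}$. Let $X$ be the Banach space of continuous functions with $\langle x\rangle^5u\in L^\infty$, and

$$\mathcal X_M=\Big\{u_0\in X:\ u_0\ge0,\ \ u_0(\omega x)=u_0(x),\ \ \int u_0=M\Big\}.$$

**Theorem 1.1 (Collision of $N$ collapsing solitons).** *Let $\tau>0$ and $N\ge2$. There is $\delta_0>0$ such that the following holds for $8\pi N<M\le8\pi N+\delta_0$.*

*(i) (Trichotomy) For every $u_0\in\mathcal X_M$, the solution of (1.1) blows up at a finite time $T$. As $t\uparrow T$, $u(t)$ converges weakly to the sum of a function $u^*\in L^1$ and one of the measures*

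$$\text{(C)}\ \ 8\pi\delta_{x=0},\qquad\text{(P)}\ \ 8\pi\sum_{j=1}^N\delta_{x=\omega^ja}\ \ (a\neq0),\qquad\text{(K)}\ \ 8\pi N\,\delta_{x=0}.$$

*(ii) (Existence and threshold) The data of type (C) and those of type (P) form nonempty open subsets of $\mathcal X_M$, at whose points $T$ is continuous. Every continuous path in $\mathcal X_M$ from one set to the other contains a datum of type (K). There are data of type (K) in $C_c^\infty(\mathbb R^2)$.*

*(iii) (Collision) For every solution of type (K) there are $t_k\uparrow T$, $\lambda_k>0$ and $\xi_k\ne0$ such that*

$$\Big\|u(t_k)-\sum_{j=1}^NU_{\lambda_k,\omega^j\xi_k}-u^*\Big\|_{L^1}\to0,\qquad\frac{\lambda_k}{|\xi_k|}\to0,\qquad\frac{|\xi_k|}{\sqrt{T-t_k}}\to0 .$$

### 1.2. Comments and novelties

**A different blowup mechanism.** The two solitons of [CGMN] are located at $\pm(2+o(1))\sqrt{T-t}$. By (iii), this law fails in $\mathcal X_M$ for every $\tau>0$, however small. A moving soliton has to drag its logarithmic potential, at a cost that diverges as $\lambda\to0$. The collision is therefore not a perturbation of the parabolic-elliptic one.

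**Collisions as a threshold.** It is conjectured in [CGMN, §1.2] that their solution separates blowup at two points from blowup of a single soliton at the origin. Part (ii) establishes this picture for (1.1), for all $N$, and with no closeness assumption to a given solution.

**Stability of the collapse.** The main analytic result is Proposition 4.1, which uses no symmetry. It says that a soliton which has collapsed cannot reopen in a limit of smooth solutions with bounded free energy. For $\tau=0$ such a statement comes from the virial identity. For $\tau>0$ that identity contains a term in $\partial_tv$ which can dominate all the others. We show that this term is, to leading order, a total derivative.

**Earlier ideas.** The $SU(2)$ zero curvature form of the Liouville equation is classical, see [DJPT]. We combine it with Uhlenbeck's gauge [Uh] to extend the elliptic quantization of [LS] to approximate solutions. Deducing blowup from an inequality between energy and dissipation follows Winkler [Wi]. Gaussian test functions were used for $\tau=0$ by Wei [Wei], and self-similar limits without diffuse part by Suzuki [Su]. Section 4 is an excess decay argument in the style of De Giorgi.

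**What is not proved.** Unlike [CGMN], we do not compute the rates of $\lambda_k$ and $\xi_k$, and (iii) is obtained along a sequence of times. We do not show that the data of type (K) form a manifold.

### 1.3. Strategy of the proof

*Step 1 (States with small dissipation).* The dissipation of the free energy is comparable to the Yang–Mills energy of an $SU(2)$ connection. Where it is small, $(u,v)$ is described by a holomorphic map into $\mathbb C^2$. Consequently, if the free energy is very negative, either it decays fast or almost all the mass sits at the origin.

*Step 2 (No reopening).* If a collapsed soliton could reopen, an iteration over scales would show that the mass around it in a disc of radius $r$ is $O(r^{2.05})$. The maximum principle shows that it is larger.

*Step 3 (Trichotomy).* A cluster at the origin absorbs the mass around it and then collapses in finite time. Self-similar limits are made of motionless atoms.

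*Step 4 (Connectedness).* By Step 2, types (C) and (P) are open. They cannot cover the convex set $\mathcal X_M$.

### 1.4. Organization of the article

Section 2 contains the notation and a regularity lemma. Steps 1 to 4 are carried out in Sections 3 to 6 respectively.

## 2. Notation and preliminary estimates

**Notation.** $B_r(x)$ is the open disc, $B_r=B_r(0)$ and $Q_r=B_r\times(-r^2,r^2)$. The radial cut-off $0\le\chi\le1$ equals $1$ on $B_{1/8}$ and is supported in $B_{1/4}$. We write $\delta_a$ for $\delta_{x=a}$; from Section 5 on, $\delta_0$ denotes the constant of Theorem 1.1 when it is not integrated against. All masses lie in $(8\pi N,8\pi N+\pi]$, and constants may depend on $N$ and $\tau$. For measures of equal mass, $\mathbf d(\nu,\nu')=\sup\{\int\varphi\,d(\nu-\nu'):\operatorname{Lip}\varphi\le1\}$.

**The Cauchy problem.** With the convention $u(t)=u_0$ for $t<0$,

$$\nabla v(t)=\int_0^\infty\nabla e^{\sigma\Delta}u(t-\tau\sigma)\,d\sigma. \tag{2.1}$$

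So $\nabla v$ is bounded as long as $u$ is. The usual Picard iteration gives a unique maximal solution in $X$, smooth and positive for $t>0$. It depends continuously on $u_0$ on compact subintervals of $[0,T)$, and $T<\infty$ forces $u$ to be unbounded. Splitting (2.1) at $\sigma=r^2$ gives

$$\int_{B_r(x)}|\nabla v(t)|\le Cr\qquad\text{for all }x,\ r,\ t. \tag{2.2}$$

A *state* is a pair $(u(t),v(t))$ at a positive time of a solution.

**Free energy.** Put $\mu=\log u-v$, so that $\partial_tu=\nabla\cdot(u\nabla\mu)$, and

$$\mathcal F=\int u\log u-\frac12\int u\Phi_u+\frac12\int|\nabla(v-\Phi_u)|^2,\qquad\mathcal D=\int u|\nabla\mu|^2+\frac1\tau\int(\Delta v+u)^2 .$$

This is the classical free energy, see [CC], and $\frac d{dt}\mathcal F=-\mathcal D$. Indeed, with $w=v-\Phi_u$, the first two terms have derivative $-\int u|\nabla\mu|^2+\int u_tw$ and the third has derivative $-\tau\int v_t^2-\int u_tw$. By Cauchy–Schwarz,

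$$\mathbf d(u(t),u(t'))\le C\int_t^{t'}\sqrt{\mathcal D}. \tag{2.3}$$

**Scaling.** Rescaling by $r$ at $(x_0,t_0)$ replaces $(u,v)$ by $(r^2u,v)(x_0+rx,t_0+r^2t)$. It changes $\mathcal D$ into $r^2\mathcal D$ and $\mathcal F$ into $\mathcal F-\gamma\log r$, where $\gamma=M^2/4\pi-2M>0$. Hence

$$\ell(t)=e^{\mathcal F(t)/\gamma}$$

is a nonincreasing length.

**Lemma 2.1 (Regularity at small mass).** *There is $m_0>0$ with the following property. Let $m$ be the supremum of $\int_{B_r(x_0)}u(t)$ over $t\in(t_0-r^2,t_0]$, increased by $r^2\sup_{B_r(x_0)}u_0$ if $t_0\le r^2$. If $m\le m_0$, then $r^2u\le Cm$ and $r|\nabla v|\le C$ on $B_{r/2}(x_0)\times(t_0-r^2/4,t_0]$. If $t_0>r^2$, the corresponding bounds hold for all derivatives.*

*Proof.* Take $r=1$, $x_0=0$, and maximize $(1-\max(|x|,\sqrt{t_0-t}))^2u$ over the cylinder. Suppose that the maximum exceeds $16$. Rescaling at the maximum point gives $u(0,0)=1$ and $u\le4$ on $B_2\times[-4,0]$. By (2.1) and the mass bound, $|\nabla v|\le C$ on $B_1\times[-1,0]$. The local maximum estimate for equations with bounded drift then gives $1\le Cm$, which is false for small $m_0$.

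So $u$, and then $\nabla v$, are bounded on smaller cylinders. The same linear estimate and Schauder theory conclude the proof. ∎

## 3. States with small dissipation

### 3.1. A holomorphic representation

For a state $(u,v)$ we set

$$D^2=\int_{B_1}u|\nabla\mu|^2+\frac1\tau(\Delta v+u)^2 .$$

We use Uhlenbeck's theorem ([Uh], [Weh, Chapter 6]) in the following form. If a smooth $SU(2)$ connection $\mathcal A$ on $\bar B_1$ has curvature $\mathsf F$ small enough in $L^2$, there is $g\in W^{2,2}(B_1,SU(2))$ such that $\mathcal B=g\mathcal Ag^{-1}-dg\,g^{-1}$ satisfies $\|\mathcal B\|_{W^{1,2}}\le C\|\mathsf F\|_{L^2}$.

**Lemma 3.1.** *If $D$ is small enough, there are a holomorphic map $f:B_1\to\mathbb C^2\setminus\{0\}$, a matrix function $G$ and a function $b$ such that*

$$v=-2\log|Gf|^2,\qquad\sqrt{u/8}=\frac{\det G\,\det(f,f')}{|Gf|^2}+b, \tag{3.1}$$

*and $\|G-I\|_{W^{1,p}}+\|b\|_{L^p}\le C_pD$ for all $p<\infty$.*

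*Proof.* Let $\phi=\sqrt{u/8}$ and $\mathcal A=\mathcal A_z\,dz+\mathcal A_{\bar z}\,d\bar z$, where

$$\mathcal A_z=\begin{pmatrix}-\frac14\partial v&0\\ \phi&\frac14\partial v\end{pmatrix},\qquad\mathcal A_{\bar z}=-\mathcal A_z^*.$$

Its curvature is

$$\partial\mathcal A_{\bar z}-\bar\partial\mathcal A_z+[\mathcal A_z,\mathcal A_{\bar z}]=\begin{pmatrix}\frac18(\Delta v+u)&-\frac12\phi\,\partial\mu\\-\frac12\phi\,\bar\partial\mu&-\frac18(\Delta v+u)\end{pmatrix},$$

which is $O(D)$ in $L^2$. Let $g$ and $\mathcal B$ be given by Uhlenbeck's theorem. Since $dg+\mathcal Bg=g\mathcal A$, the columns $g_1,g_2$ of $g$ satisfy

$$(\bar\partial+\mathcal B_{\bar z})g_1=\tfrac14(\bar\partial v)g_1,\qquad(\partial+\mathcal B_z)g_1=-\tfrac14(\partial v)g_1+\phi g_2 .$$

Solve $G=I-\frac1{\pi z}*(\mathbf 1_{B_1}\mathcal B_{\bar z}G)$ in $L^\infty$ by a Neumann series. Then $\bar\partial G=-\mathcal B_{\bar z}G$ and $\|G-I\|_{W^{1,p}}\le C_pD$.

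By the first identity, $f=e^{-v/4}G^{-1}g_1$ is holomorphic, and $|Gf|^2=e^{-v/2}$. By the second,

$$\phi=\det\big(g_1,(\partial+\mathcal B_z)g_1\big)=\frac{\det\big(Gf,(\partial+\mathcal B_z)(Gf)\big)}{|Gf|^2}.$$

This is (3.1), with $|b|\lesssim|\partial G|+|\mathcal B|$. ∎

We fix $\alpha=0.99$. Given $(\lambda,\zeta)$, we write

$$\varrho=(\lambda^2+|x-\zeta|^2)^{1/2},\qquad V_{\lambda,\zeta}=-4\log\varrho=\Phi_{U_{\lambda,\zeta}}.$$

**Lemma 3.2 (Near one soliton).** *There is $\eta_0>0$ with the following property. Assume that $D\le\eta$ and $\inf_c\|v+4\log|x|-c\|_{L^1(B_1)}\le\eta$ for some $\eta\le\eta_0$. Then there are $\lambda>0$, $\zeta$, $H\in\mathbb R$ and a function $b\ge0$ such that, with $U=U_{\lambda,\zeta}$,*

$$|v-V_{\lambda,\zeta}-H|\lesssim\varrho^\alpha,\qquad|\sqrt u-\sqrt U|\le C\varrho^\alpha\sqrt U+b\qquad\text{on }B_{1/2}. \tag{3.2}$$

*Here $\|b\|_{L^p}\le C_p\big(D+(\int_{B_1\setminus B_{1/2}}u)^{1/2}\big)$, and $\lambda+|\zeta|\to0$ as $\eta\to0$. Moreover, for every $\xi\in\mathbb R^2$,*

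$$\lambda+|\zeta-\xi|\lesssim\Big(\int_{B_1}|x-\xi|^2u\Big)^{1/2}. \tag{3.3}$$

*Proof.* We may add a constant to $v$. Then the subharmonic function $\log|f|$ is close to $\log|z|$ in $L^1$. By Montel's theorem, $f$ is close in $C^2(B_{7/8})$ to $z\mathbf e$ for some unit vector $\mathbf e$. Let $\zeta_0$ be the zero of $\langle f,\mathbf e\rangle$ near $0$. Put $F=G(\zeta_0)f$ and $\tilde G=GG(\zeta_0)^{-1}$, so that $\tilde G=I+O(D|z-\zeta_0|^\alpha)$.

The vector $F(\zeta_0)$ is nonzero and almost orthogonal to $F'(\zeta_0)$. Hence

$$|F(\zeta_0)+(z-\zeta_0)F'(\zeta_0)|^2=A^2(\lambda^2+|z-\zeta|^2)$$

with $A\approx1$, $\lambda>0$ and $|\zeta-\zeta_0|\le\lambda$. As $F''$ is small, $|Gf|$ is comparable to $\varrho$ and equals $A\varrho(1+O(\varrho^\alpha))$. This gives the estimate on $v$.

The Wronskian $W=\det(F,F')$ satisfies $|W(\zeta_0)|=A^2\lambda$ and $|W'(\zeta_0)|\lesssim|F(\zeta_0)|\lesssim\lambda$. By (3.1) on an annulus and the maximum principle,

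$$\sup_{B_{3/4}}|W|\lesssim\beta_0:=D+\Big(\int_{B_1\setminus B_{1/2}}u\Big)^{1/2}.$$

Taylor's formula gives $|W|=A^2\lambda(1+O(\varrho))+O(\beta_0\varrho^2)$. We insert this in (3.1), using $\det G\det(f,f')=W\det\tilde G$, and obtain the estimate on $\sqrt u$.

Finally, on $B_\lambda(\zeta)$ we have $\sqrt U\le2\sqrt u+2b$, and $b$ is small in $L^2$ there. Multiplying by $|x-\xi|$ and taking $L^2$ norms gives (3.3). ∎

It follows from (3.2) that

$$|u-U|\lesssim\varrho^\alpha U+\sqrt U\,b+b^2 . \tag{3.4}$$

### 3.2. Limits of states

**Lemma 3.3.** *Let $(u_n,v_n)$ be states with $\mathcal D_n\to0$ and $u_n\rightharpoonup\nu$ vaguely. Then $\nu$ is a soliton, or a finite (possibly empty) sum of atoms with masses in $8\pi\mathbb N$. Moreover $v_n\to\Phi_\nu$ in $L^1_{loc}$ up to constants, and $u_n$ is bounded in $L^2_{loc}$ away from the atoms.*

*Proof.* By (2.2), a subsequence of $v_n$ converges in $L^1_{loc}$, up to constants, to some $v$ with $-\Delta v=\nu$. Apply Lemma 3.1 on a large disc. By Montel's theorem $f_n\to f\not\equiv0$, and $v=-2\log|f|^2$. So

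$$\nu=8\pi\sum_jk_j\delta_{a_j}+\frac{8|W|^2}{|f|^4},\qquad W=\det(f,f'),$$

where $f$ vanishes to order $k_j$ at $a_j$. Away from the $a_j$, $\sqrt{u_n/8}\to W/|f|^2$ in every $L^p_{loc}$. The holomorphic function $W$ is thus nonnegative, hence constant.

If $W=0$, then $\nu$ is atomic. Otherwise $f$ has no zero and $\nu=8W^2e^v$. In that case $\nu$ is a soliton, by the classification [CL] of the solutions of $-\Delta v=e^v$ on $\mathbb R^2$ with $\int e^v<\infty$. Lastly, $\nabla v-\nabla\Phi_\nu$ is harmonic and satisfies (2.2), so it vanishes. ∎

We call a state *symmetric* if it is invariant under $x\mapsto\omega x$.

**Lemma 3.4.** *Let $\mathcal D_n$ be bounded and $u_n\rightharpoonup\nu$. Then the atoms of $\nu$ have masses in $8\pi\mathbb N$. If the states are symmetric, the atomic part of $\nu$ is zero or of one of the forms (C), (P), (K).*

*Proof.* For the first claim, rescale at the atom by $r_n\to0$ slowly enough, and apply Lemma 3.3.

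Since $M<8\pi(N+1)$, it remains to exclude an atom $8\pi k$ at the origin with $2\le k<N$. Rescale by the radius $r_n\to0$ such that $\int_{B_{r_n}}u_n=8\pi k-\pi$. The limit has mass greater than $8\pi$, so it is atomic. Its mass is less than $8\pi N$, so by symmetry it is supported at the origin. Its mass is then $8\pi k-\pi$, which contradicts Lemma 3.3. ∎

### 3.3. A lower bound for the free energy

**Proposition 3.5.** *Let $\beta<8\pi N$. There is $C_\beta$ such that every symmetric state with $r^2\mathcal D\le1$ and $\int_{B_r}u\le\beta$ satisfies $\ell\ge r/C_\beta$.*

*Proof.* By scaling we take $r=1$, and we must bound $\mathcal F$ from below.

**Step 1.** *Local structure.* We claim that there are $r_1,C>0$ with the following property. For each $x_0$ there is $U$, a soliton or zero, such that

$$\|(u-U)_+\|_{L^{6/5}(B_{r_1}(x_0))}\le C,\qquad\text{and }U=0\text{ if }\int_{B_{2r_1}(x_0)}u\le4\pi .$$

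If not, there are states and points $x_n$ for which, after rescaling by $1/n$ at $x_n$, this fails with $r_1=1$ and $C=n$. Let $\nu$ be the limit given by Lemma 3.3. Its mass is at most $8\pi$. This follows from symmetry if $x_n$ stays away from $0$, and from Lemma 3.4 and $\beta<8\pi N$ if $x_n\to0$.

If $\nu$ has no atom in $\bar B_1$, then $U=0$ is admissible. Otherwise $\nu=8\pi\delta_a$ with $|a|\le1$. Then Lemma 3.2 applies on $B_8(a)$, and the right side of (3.4) is bounded in $L^{6/5}$ because $U\le8\varrho^{-2}$. Both cases are contradictory.

**Step 2.** *Small distances.* Let $P=\frac1{4\pi}\log_+\frac1{|\cdot|}*u$. Tile the plane by squares of side $r_1/4$ and apply Step 1 at their centres. On a square where $U=0$ we have $P\le C$.

The number of other squares is bounded. On such a square, $P\le C+\log_+\varrho^{-2}$. The contribution of $(u-U)_+$ to $\int uP$ is then bounded. For $u_1=\min(u,U)$,

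$$u_1\log_+\varrho^{-2}\le u_1\log_+U+U\log\frac{\varrho^2}{\lambda^2}\le u\log_+u+U\Big(1+\log\frac{\varrho^2}{\lambda^2}\Big),$$

and the integral of the last term is a universal constant. Hence $\int uP\le\int u\log_+u+C$.

**Step 3.** *Large distances.* For each $y$ we have $u\log_+(1/u)\le3u\log\langle x-y\rangle+\langle x-y\rangle^{-3}$. Average in $y$ against $u/M$ and use $3/M\le1/4\pi$. This gives

$$\int u\log_+\frac1u\le\frac1{4\pi}\iint u(x)u(y)\log_+|x-y|+C .$$

Together with Step 2, this yields $\mathcal F\ge-C$. ∎

## 4. A collapsed soliton cannot reopen

No symmetry is assumed in this section.

**Proposition 4.1.** *Let $u$ be a solution that blows up at $T<\infty$, such that $u(t)$ converges as $t\uparrow T$ to a measure with an atom of mass exactly $8\pi$. Let $u_n$ be solutions of the same mass with $u_n(0)\to u(0)$ in $X$, and let $\eta>0$. It is impossible that all the $u_n$ exist on $[0,T+\eta]$ with $\inf_n\mathcal F_n(T+\eta)>-\infty$.*

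### 4.1. The excess

Consider a solution which, after rescaling, is smooth for $|t|\le1$. We introduce the scale invariant quantities

$$\mathcal E(r)=\iint_{Q_r}u|\nabla\mu|^2+\tau v_t^2,$$

$$h(r)=\inf_c\sup_{|t|<r^2}\int_{B_r}\Big(\frac{\big|v+4\log|x|-c\big|}{r^2}+\frac{|x|u}r\Big),$$

$$\kappa(r)=\sup_{|t|<r^2}\Big(\Big|\int_{B_r}u-8\pi\Big|+\inf_\xi\frac1{r^2}\int_{B_r}|x-\xi|^2u\Big).$$

In Sections 4.1 to 4.3, $o(\cdot)$ refers to $\varepsilon\to0$, and we assume

$$h(1)\le\varepsilon,\qquad\kappa(1)\le K:=\varepsilon^{2.1}. \tag{4.1}$$

We normalize $v$ so that $c=0$ is optimal in $h(1)$. The centre $\xi(t)=\int x\chi u/\int\chi u$ then satisfies

$$|\xi|\lesssim h(1)+\sqrt K,\qquad|\dot\xi|\lesssim D(t),\qquad\int_{B_1}|x-\xi|^2u+\int_{B_1\setminus B_{1/100}}u\lesssim K. \tag{4.2}$$

A time is *good* if $D(t)\le\eta_0$, and *bad* otherwise. At a good time Lemma 3.2 applies, with

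$$\lambda+|\zeta-\xi|\lesssim\sqrt K,\qquad\|b\|_{L^p}\lesssim D+\sqrt K. \tag{4.3}$$

Below, $q>1$ is an exponent close enough to $1$.

### 4.2. A local energy estimate

**Lemma 4.2.** *Assume (4.1). Let $t_1\in[-\frac12,-\frac14]$ and $t_2\in[\frac14,\frac12]$ satisfy $D(t_i)\le\varepsilon$. Then*

$$\mathcal E(1/8)\le10^{-3}\big(D(t_1)^2+D(t_2)^2\big)+Ch(1)^2+o(\varepsilon^2).$$

*Proof.* Write $h=h(1)$ and $z=v+4\log|x|$.

**Step 1.** *The energy identity.* On the support of $\nabla\chi$, for $|t|\le\frac12$, Lemma 2.1 gives $u,\nabla u=O(K)$. The heat equation for $z$ then gives $z,\nabla z,z_t=O(h+K)$. Define

$$E=\int\chi\Big(u\log u-u-uv+\frac12|\nabla v|^2\Big)-4\int z\,\frac{x\cdot\nabla\chi}{|x|^2}.$$

Then

$$\dot E+\int\chi\big(u|\nabla\mu|^2+\tau v_t^2\big)=-\int\mu\,u\nabla\mu\cdot\nabla\chi-\int z_t\nabla z\cdot\nabla\chi=O(h^2+K|\log K|),$$

where the term $\log u\,\nabla u\cdot\nabla\chi$ is integrated by parts. It therefore suffices to prove that, at $t=t_i$ and for a universal constant $E_*$,

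$$|E-E_*|\le10^{-3}D^2+Ch^2+o(\varepsilon^2). \tag{4.4}$$

**Step 2.** *The potential.* Put $V=V_{\lambda,\zeta}$, $w=v-V$ and $\Lambda(u)=u\log u-u-uV$. Expanding $|\nabla v|^2$ gives

$$E=\int\chi\Big(\Lambda(u)+\frac12|\nabla V|^2\Big)-\int\chi(u-U)w+\frac12\int\chi|\nabla w|^2+O(h^2+K).$$

Indeed, the terms on the support of $\nabla\chi$ equal $-4\int(V+4\log|x|)\,x\cdot\nabla\chi/|x|^2+O(h^2+K)$. There, the circular averages of $V+4\log|x|$ are $O(\lambda^2)$.

By (3.4) and (4.3), $\|u-U\|_{L^q(B_{1/2})}=o(\varepsilon)$. Also $\Delta w=\tau v_t-(u-U)$ and $\|w\|_{L^1(B_1)}\lesssim h+\sqrt K$. Hence $\|w\|_{W^{2,q}(B_{1/4})}\lesssim D+h+o(\varepsilon)$. Interpolating with the $L^1$ bound, the two integrals containing $w$ are bounded by the right side of (4.4).

Since $V=\log U-\log(8\lambda^2)$, a direct computation gives

$$\int\chi\Big(\Lambda(U)+\frac12|\nabla V|^2\Big)=E_*+O\big(\lambda^2|\log\lambda|+|\zeta|^2\big).$$

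**Step 3.** *The density.* It remains to show that $\int\chi(\Lambda(u)-\Lambda(U))=o(\varepsilon^2)$. We have

$$\Lambda(u)-\Lambda(U)=(u-U)\log(8\lambda^2)+\Big(u\log\frac uU-u+U\Big).$$

The last bracket is $O\big(|\log\lambda|(\sqrt u-\sqrt U)^2+b^3\big)$, as one sees by treating $\{b\le\sqrt U\}$ and its complement separately. Note that $\int b^3\lesssim\varepsilon^3$.

Suppose first that $\lambda\ge\varepsilon^3$, so that $|\log\lambda|\le3|\log\varepsilon|$. We have $\int\chi(u-U)=O(K)$. Using (3.2) inside $B_R(\zeta)$ and (4.2) outside, with $R=\varepsilon^{0.02}$,

$$\int\chi(\sqrt u-\sqrt U)^2\lesssim\lambda^{2\alpha}+R\varepsilon^2+K/R^2\lesssim\varepsilon^{2.02}.$$

This proves the claim in this case.

Suppose now that $\lambda<\varepsilon^3$, and take $R=\lambda^{0.1}$. By (3.4), $\int_{B_R(\zeta)}|u-U|\lesssim\lambda^{0.9}+R\varepsilon^2$. So the contribution of $B_R(\zeta)$ is $o(\varepsilon^2)$. On the rest of $B_{1/4}$, $u$ has mass $O(K)$ and is bounded in $L^2$. There $\int|\Lambda(u)|\lesssim K^{0.99}$ and $\int|\Lambda(U)|\lesssim\lambda^{1.8}|\log\lambda|$. Both are $o(\varepsilon^2)$. ∎

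### 4.3. Improvement of the excess

**Lemma 4.3.** *There are $\vartheta\in(0,1)$ and $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Assume (4.1), $\mathcal E(1)\le\varepsilon^2$, and*

$$\int_{B_{\varepsilon^3}}u(0)\ge8\pi-\varepsilon^3. \tag{4.5}$$

*Then, with $\varepsilon'=\vartheta^{0.98}\varepsilon$, we have $\mathcal E(\vartheta)\le\varepsilon'^2$, $h(\vartheta)\le\varepsilon'$ and $\kappa(\vartheta)\le\varepsilon'^{\,2.1}$.*

*Proof.* We fix a small $\vartheta=8^{-J}$ and then let $\varepsilon\to0$. We have $\int_{-1}^1D\lesssim\varepsilon$ and $\int_{\rm bad}(1+D)\lesssim\varepsilon^2$. Put $R=\varepsilon^{2/3}$.

**Step 1.** *Parameters.* At good times,

$$\|v-V_{\lambda,\zeta}-H\|_{L^2(B_R)}+\|\varrho(u-U)\|_{L^q(B_{1/2})}\lesssim\varepsilon^{5/4},\qquad\lambda^2\lesssim\frac K{|\log\varepsilon|}. \tag{4.6}$$

The first norm is $O(R^{1+\alpha})$ by (3.2). For the second, use (3.4) in $B_R$ and (4.2) outside to get

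$$\|\varrho(u-U)\|_{L^1}\lesssim\lambda^{1+\alpha}+\lambda R^\alpha+R^{2+\alpha}+K/R\lesssim\varepsilon^{4/3}.$$

Then interpolate with the $L^{3/2}$ norm, which is bounded. The last bound in (4.6) follows from

$$\lambda^2\log(R/\lambda)\lesssim\int_{B_R}\varrho^2U\lesssim\int_{B_R}\varrho^2(u+b^2)\lesssim K.$$

At all times, define

$$\bar\lambda(t)=\frac{\int\chi|x-\xi|u}{\int|y|U_{1,0}},\qquad\bar V=V_{\bar\lambda,\xi}.$$

Then $|\dot{\bar\lambda}|\lesssim D$. By (4.6), $|\bar\lambda-\lambda|+|\xi-\zeta|\lesssim\varepsilon^{5/4}$ at good times. Changing the parameters of $V$ by $\eta$ changes it by $O(\eta|\log\eta|^{1/2})$ in $L^2(B_1)$. Across an interval of bad times, $\bar\lambda$, $\xi$ and $v\in L^2(B_1)$ move by $O(\varepsilon^2)$. Therefore, at all times,

$$\inf_H\|v-\bar V-H\|_{L^2(B_R)}\lesssim\varepsilon^{6/5},\qquad\bar\lambda^2=o(K). \tag{4.7}$$

**Step 2.** *A total derivative.* Let $\Psi_{\lambda,\zeta}=4\lambda^2/\varrho^2$ and $\Psi=\Psi_{\bar\lambda,\xi}$. Let $\tilde\Psi$ be $\Psi$ minus its average on $B_R$, extended by zero outside $B_R$. Then

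$$\|\tilde\Psi\|_{L^2}\lesssim\varepsilon,\qquad\|\partial_t\tilde\Psi\|_{L^2}\lesssim D,\qquad\|\Psi-\tilde\Psi\|_{L^2}\lesssim\varepsilon^{5/4},\qquad\int|\partial_t\bar V|\,|\Psi-\tilde\Psi|\lesssim\varepsilon^{5/4}D .$$

The motion of $\xi$ does not contribute to $\int\Psi\,\partial_t\bar V$, by parity, and we find

$$\int_{\mathbb R^2}\Psi\,\partial_t\bar V=-8\pi\frac d{dt}\bar\lambda^2 .$$

Put $Z=\int(v-\bar V)\tilde\Psi-8\pi\bar\lambda^2$. Since $\tilde\Psi$ and $\partial_t\tilde\Psi$ have zero mean, (4.7) gives at all times

$$\int v_t\tilde\Psi=\dot Z+O(\varepsilon^{6/5}D),\qquad Z=O(\varepsilon^{11/5})+o(K)=o(K). \tag{4.8}$$

**Step 3.** *An almost conserved quantity.* Fix $t_*\in[2\vartheta^2,6\vartheta^2]$. For $t\in[-\vartheta^2,t_*-\vartheta^{11}]$ put $s=t_*-t$ and

$$\psi(x,t)=s\,e^{-|x|^2/4s}\chi(4x),\qquad Y(t)=\int\psi(x-\xi,t)\,u-8\pi s .$$

We claim that the oscillation of $Y$ is at most $\vartheta^{11}K$. In this step the implicit constants may depend on $\vartheta$. We have

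$$\dot Y=\Big(\int u\,\psi_t(x-\xi)-8\pi\psi_t(0)\Big)-\dot\xi\cdot\int u\nabla\psi(x-\xi)-\int u\nabla\psi(x-\xi)\cdot\nabla\mu .$$

The three terms are $O(K)$, $O(KD)$ and $O(\sqrt KD)$. So the bad times contribute $o(K)$ to the variation of $Y$, and also to that of $Z$ by (4.8).

At a good time we replace $\xi$ by $\zeta$ in the first and third terms, at the cost of $o(K)+O(\varepsilon^{5/4}D)$. We use coordinates centred at $\zeta$, with $r=|x|$. Set $w=v-\Phi_{\chi u}$ and $\tilde u=\chi u-8\pi\delta_\zeta$. Then

$$-\int u\nabla\psi\cdot\nabla\mu=\int u\Delta\psi-\frac1{4\pi}\iint k(x,y)\,\chi u(x)\,\chi u(y)+\int u\nabla\psi\cdot\nabla w,$$

where $k(x,y)=(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)/|x-y|^2$.

Let $k_0=\psi_r/r$, so that $k_0(0)=-\frac12$. From

$$k(x,y)=k_0(x)+(k_0(x)-k_0(y))\frac{y\cdot(x-y)}{|x-y|^2}$$

and the symmetry of $k$, we get $k(x,y)=k_0(x)+k_0(y)-k_0(0)+O(|x||y|)$. By (4.6), $(\int r\chi u)^2\lesssim\lambda^2+\varepsilon^{5/2}=o(K)$. Since $\int\chi u=8\pi+O(K)$, the terms of order one cancel, and

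$$\int u\Delta\psi-\frac1{4\pi}\iint k\,\chi u\,\chi u=\langle\tilde u,\Delta\psi-4k_0\rangle+o(K).$$

We turn to the term in $w$. On $B_{1/8}$ we have $\Delta w=\tau v_t$, and $w$ is $O(\varepsilon)$ in $L^1(B_1)$. So $\|\nabla w\|_{L^p(B_{1/10})}\lesssim D+\varepsilon$ for all $p<\infty$. By (4.6) we may replace $u$ by $U$, at the cost of $O(\varepsilon^{5/4}(D+\varepsilon))$.

Now $U\nabla\psi=-\nabla\Gamma$, where $\Gamma(r)=\int_r^\infty U\psi_r\,dr$. As $|\psi_r+r/2|\lesssim\min(r^3,r)$, we have $\|\Gamma+\frac12\Psi_{\lambda,\zeta}\|_{L^2(B_1)}\lesssim\lambda^2$. Also $\|\Psi_{\lambda,\zeta}-\tilde\Psi\|_{L^2}\lesssim\varepsilon^{5/4}$. Thus

$$\int U\nabla\psi\cdot\nabla w=\tau\int\Gamma v_t=-\frac\tau2\dot Z+O(\varepsilon^{6/5}D).$$

Collecting terms, at good times

$$\frac d{dt}\Big(Y+\frac\tau2Z\Big)=\Big\langle\tilde u,\ \psi_t+\psi_{rr}-\frac3r\psi_r\Big\rangle+O(\varepsilon^{6/5}D)+o(K).$$

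The function $se^{-r^2/4s}$ solves $\psi_t+\psi_{rr}-3\psi_r/r=0$. Only the cut-off contributes to the bracket, which is therefore at most $Ce^{-c/\vartheta^2}K$, with $C$ and $c$ independent of $\vartheta$. Integrating in time and using $Z=o(K)$ proves the claim.

**Step 4.** *Improvement of $\kappa$.* By (4.5) and (4.1), $|\xi(0)|\lesssim K$ and $Y(0)\ge-o(K)$. By (4.1), $Y(t_*-\vartheta^{11})\le\vartheta^{11}K$. Step 3 then gives $|Y|\le\vartheta^{10}K$ on the whole interval.

Let $g_j(x)=e^{-|x|^2/4j\vartheta^2}\chi(4x)$. Varying $t_*$, we obtain

$$\Big|\int g_j(x-\xi)\,u(t)-8\pi\Big|\le\vartheta^8K\qquad\text{for }|t|\le\vartheta^2,\ \ j=3,5 .$$

Subtracting, $\int(g_5-g_3)(x-\xi)\,u\le2\vartheta^8K$. The nonnegative function $(g_5-g_3)(x-\xi)$ dominates, up to a universal constant, both $\vartheta^{-2}|x-\xi|^2\mathbf 1_{B_\vartheta}$ and $|\mathbf 1_{B_\vartheta}-g_3(x-\xi)|$. Hence $\kappa(\vartheta)\le C\vartheta^8K\le\varepsilon'^{\,2.1}$.

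**Step 5.** *Improvement of $h$.* We have $\|v(t)-v(0)\|_{L^2(B_1)}\lesssim\varepsilon$. By (4.7), $\bar V(t)-\bar V(0)$ is $O(\varepsilon)$ in $L^2(B_R)$ modulo constants. On the annulus $C\varepsilon<|x|<R$,

$$\bar V=-4\log|x|+4\frac{x\cdot\xi}{|x|^2}+O\Big(\frac{\varepsilon^2}{|x|^2}\Big).$$

Projecting on the first Fourier mode gives $|\xi(t)-\xi(0)|\,|\log\varepsilon|^{1/2}\lesssim\varepsilon$. Hence $\int_{B_1}|x|u(t)=o(\varepsilon)$ for all $|t|<1$.

The function $z=v+4\log|x|$ solves $\tau z_t-\Delta z=u-8\pi\delta_{x=0}$. Let $z_1$ solve this heat equation with source $\chi u-8\pi\delta_{x=0}$ and $z_1(-1)=0$. We have

$$\|e^{\sigma\Delta}(\chi u-8\pi\delta_{x=0})\|_{L^1}\lesssim K+\sigma^{-1/2}o(\varepsilon),$$

so $z_1=o(\varepsilon)$ in $L^\infty_tL^1_x$. The difference $z-z_1$ is caloric in $B_{1/8}\times(-1,1)$ and is $O(\varepsilon)$ in $L^\infty_tL^1_x$. Interior estimates give, for each fixed $r\le1$,

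$$h(r)\le Cr\varepsilon+o(\varepsilon),$$

with $C$ independent of $r$.

**Step 6.** *Improvement of $\mathcal E$.* For $j<J$, apply Lemma 4.2 at scale $8^{-j}$, with a fixed multiple of $\varepsilon$ in place of $\varepsilon$. Choose the times so that $D(t_i)^2\le4\mathcal E(8^{-j})$. We get

$$\mathcal E(8^{-j-1})\le\tfrac1{125}\mathcal E(8^{-j})+C\,64^{-j}\varepsilon^2+o(\varepsilon^2).$$

Hence $\mathcal E(\vartheta)\le C\vartheta^2\varepsilon^2+o(\varepsilon^2)$. The lemma follows by taking $\vartheta$ small and then $\varepsilon_0$ small. ∎

### 4.4. Proof of Proposition 4.1

Assume the contrary. Translate space and time so that the atom is at $(0,0)$.

**Step 1.** *The excess is small at some scale.* The total dissipation of $u_n$ is bounded. Along a subsequence, $\sqrt{\mathcal D_n}$ converges weakly in $L^2$ and $\mathcal D_n\,dt$ converges to a finite measure. By (2.3), $u_n(t)$ converges uniformly for $\mathbf d$ to some $\nu(t)$. We have $\nu(t)=u(t)$ for $t<0$, and $\mathbf d(\nu(t),\nu(0))=o(|t|^{1/2})$.

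So, as $n\to\infty$ and then $r\to0$, the solutions rescaled by $r$ converge vaguely to $8\pi\delta_{x=0}$, uniformly for bounded times. By (2.1), $\nabla v_n\to-4x/|x|^2$ in $L^1_{loc}$ with the same uniformity. The equation for $v_n$ shows that the additive constant can be chosen independent of time. Thus

$$\lim_{r\to0}\limsup_n\big(h_n(r)+\kappa_n(r)\big)=0 .$$

The limit of $\mathcal D_n\,dt$ gives vanishing mass to $\{r^2/4\le|t|\le r^2/2\}$ as $r\to0$. Lemma 4.2 then shows that $\lim_{r\to0}\limsup_n\mathcal E_n(r)=0$.

**Step 2.** *Upper bound.* At each fixed scale, (4.5) holds for $n$ large, because $\nu(0)$ has an atom $8\pi$ at the origin. We may therefore iterate Lemma 4.3 from a small scale $r_0$. Since $0.98\times2.1>2.05$, this gives

$$\limsup_n\kappa_n(r)\le Cr^{2.05}\qquad\text{for }r=\vartheta^kr_0,\ k\in\mathbb N. \tag{4.9}$$

**Step 3.** *Lower bound.* Let $a=0.02$ and $\Omega=\{|x|<r_1,\ -|x|^2/a<t<0\}$. By Step 1 and Lemma 2.1, on $\Omega$ the quantity

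$$|x|\,\Big|\nabla v+\frac{4x}{|x|^2}\Big|+|x|^2|\Delta v|$$

is as small as we wish if $r_1$ is small. The function $\underline u=|x|^a+a\,t\,|x|^{a-2}$ satisfies, for $t<0$,

$$\Big(\Delta+\frac{4x}{|x|^2}\cdot\nabla-\partial_t\Big)\underline u=a(a+3)|x|^{a-2}+a(4-a^2)|t||x|^{a-4}\ge3a|x|^{a-2}.$$

It is thus a subsolution in $\Omega$ of $u_t=\Delta u-\nabla v\cdot\nabla u-u\Delta v$. It vanishes on $|x|^2=a|t|$. On $|x|=r_1$, $u$ is smooth up to $t=0$ and is bounded below by the strong maximum principle.

By comparison, $\nu(0)\ge c|x|^a$ near the origin. Hence $\liminf_n\kappa_n(r)\ge c\,r^{2.02}$, which contradicts (4.9). ∎

## 5. Finite time blowup and the three singularities

From now on $u_0\in\mathcal X_M$. We set $\beta=8\pi N-\delta_0$ and $m_1=3\delta_0$, where the constant $\delta_0$ is fixed in Lemma 5.2. Let $C_0=2C_\beta$.

A time is *slow* if $\mathcal D\le(C_0\ell)^{-2}$, and *fast* otherwise. By Proposition 3.5 and $\dot\ell=-\ell\mathcal D/\gamma$,

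$$\text{at slow times}\quad\int_{B_{C_0\ell}}u>\beta;\qquad\text{at fast times}\quad\sqrt{\mathcal D}\lesssim-\dot\ell,\quad1\lesssim-\frac d{dt}\ell^2. \tag{5.1}$$

### 5.1. Clusters

**Lemma 5.1.** *If $t_0+C\ell(t_0)^2\le t<T$, then $\int_{|x|>C\ell(t_0)}u(t)\le m_1$.*

*Proof.* By (5.1), the fast times after $t_0$ have measure $O(\ell(t_0)^2)$. So $[t_0,t]$ contains slow times, and we let $t'$ be their supremum. At $t'$, the mass outside $\bar B_{C_0\ell(t_0)}$ is at most $2\delta_0$. By (2.3) and (5.1), $\mathbf d(u(t'),u(t))\lesssim\ell(t_0)$. The claim follows. ∎

**Lemma 5.2 (Absorption).** *If $\delta_0$ is small enough, there is $A>1$ with the following property. Let $0\le t_1<t_2<T$, $s_1\ge\rho^2$ and $s_0=s_1+t_2-t_1$. Assume that*

$$\int_{|x|>\rho/A}u(t)\le m_1\qquad\text{for }t\in[t_1-4As_0,\,t_2].$$

*If this interval contains $0$, assume also that $|x|^2u_0\le m_1$ for $|x|\ge\rho/2$. Then for every $R>0$,*

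$$\int_{B_{2\sqrt{s_1}}}u(t_2)\ge\int_{B_R}u(t_1)-\frac{MR^4}{s_0^2}-\frac{8M\rho^2}{s_1}.$$

*Proof.* Let $t\in[t_1,t_2]$ and $\rho\le r=|x|\le2\sqrt{s_0}$. We compute $x\cdot\nabla v$ from (2.1).

- The times before $t-Ar^2$ contribute $O(A^{-1/2})$.
- At later times, the mass in $B_{\rho/A}$ contributes $-M/2\pi+O(m_1+A^{-1/2})$.
- The remaining mass contributes $O(m_1)$, since $u\lesssim m_1/r^2$ near $(x,t)$ by Lemma 2.1.

As $M>16\pi$, we get $x\cdot\nabla v\le-7$ for $\delta_0$ small and $A$ large.

Let $s=s_1+t_2-t$ and $\psi=\big(1-(r^2-\rho^2)_+^2/s^2\big)_+$. Where $r>\rho$ and $\psi>0$,

$$s^2(\partial_t+\Delta+\nabla v\cdot\nabla)\psi\ge26(r^2-\rho^2)-16r^2+8\rho^2\ge-8\rho^2 .$$

The function $\psi$ is $C^{1,1}$ across $r=\rho$, and its corner at the edge of its support contributes positively to $\Delta\psi$. Hence $\frac d{dt}\int\psi u\ge-8M\rho^2/s^2$. Integrating in time gives the result. ∎

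**Lemma 5.3 (Collapse).** *For $m>0$ there is $R_0>0$, depending also on an upper bound for $\mathcal F(0)$, with the following property. If $R\le R_0$ and $\int_{B_R}u(t)\ge8\pi N+m$ for all $t\in[t_0,T)$, then $T\le t_0+3\sqrt R$.*

*Proof.* The interval $[8\pi N+m/2,M]$ contains no multiple of $8\pi$. By Lemma 3.3 there is therefore $c>0$ such that $\int_{B_R}u\ge8\pi N+m/2$ implies $R^2\mathcal D\ge c$.

It follows that $\ell(t_0+R)\le\ell(0)e^{-c/\gamma R}\le R^4$. By Lemma 5.1, the mass outside $B_{CR^4}$ is at most $m_1$ after the time $t_0+2R$. Apply Lemma 5.2 on $[t-R,t]$, with $\rho=R^3$ and $s_1=R^4/4$. We obtain

$$\int_{B_{R^2}}u(t)\ge8\pi N+m-R\qquad\text{for all }t\in[t_0+2\sqrt R,T).$$

We iterate with the radii $R^{2^k}$. The total loss of mass is less than $m/2$, and the total delay is less than $3\sqrt R$. If $T>t_0+3\sqrt R$, the smooth function $u(t_0+3\sqrt R)$ would have an atom, which is absurd. ∎

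**Proposition 5.4.** *$T<\infty$ for every $u_0\in\mathcal X_M$.*

*Proof.* Suppose that $T=\infty$. By Lemma 5.1 and tightness on bounded time intervals, the hypotheses of Lemma 5.2 hold for all times if $\rho$ is large. Take $t_1=0$, then $R$ large, then $s_1$ large. We find a fixed disc that contains the mass $8\pi N+m$ at all times, where $m=(M-8\pi N)/2$.

Rescaling by a large factor makes the radius of this disc smaller than $R_0$ and makes $\mathcal F(0)\le0$. Lemma 5.3 then gives $T<\infty$, a contradiction. ∎

### 5.2. The singularity

**Proposition 5.5.** *Parts (i) and (iii) of Theorem 1.1 hold.*

*Proof.* Define $d(t)$ by $\int_{B_{d(t)}}u(t)=\beta$. In Steps 1 and 2 we prove (i), and we show that in case (K) there are times $t_k'\uparrow T$ with

$$d(t_k')^2\,\mathcal D(t_k')\to0,\qquad d(t_k')=o\big(\sqrt{T-t_k'}\big). \tag{5.2}$$

**Step 1.** *The case $\ell(t)\ge(T-t)^{50}$ for all $t$ near $T$.*

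For $C$ large, $-\mathcal F(t)+C\log(T-t)\to-\infty$. Let $t_k$ maximize this function on $[T-1/k,T)$, and put $r_k=\sqrt{T-t_k}$. Then

$$\int_{t_k}^t\mathcal D\le C\log\frac{T-t_k}{T-t}\qquad\text{for }t_k<t<T. \tag{5.3}$$

Summing over dyadic intervals gives $\int_{t_k}^T\sqrt{\mathcal D}\lesssim r_k$. So $u(t)$ converges for $\mathbf d$ to a measure $\nu_T$. By Lemma 2.1, $u$ stays bounded and converges in $L^1$ away from the atoms of mass at least $m_0$. There is thus at least one such atom. Let $m\delta_{x_0}$ be one of them.

Rescale by $r_k$ at $(x_0,T)$. By (5.3) and (2.3), a subsequence converges vaguely, uniformly on $[-1,0]$, to a continuous curve $\nu(t)$. We have $\nu(0)=m\delta_{x=0}$. Each $\nu(t)$ has mass $m$, and its mass outside $B_R$ is $O(1/R)$.

*There is no diffuse part.* Let $\Sigma$ be the set of points $(x,t)$ with $\nu(t)(\{x\})\ge m_0$. It is closed and bounded, and its time slices are finite. By Lemma 2.1, $\nu$ is a smooth nonnegative solution of a linear parabolic equation off $\Sigma$, up to $t=0$, where it vanishes. By the strong maximum principle it vanishes for large $|x|$, and then on each time slice off $\Sigma$. So $\nu(t)$ is purely atomic.

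By (5.3) and Fatou's lemma, Lemma 3.4 applies at almost every time. If $x_0\ne0$, then $m\le M/N$, so $m=8\pi$. If $x_0=0$, then $m\in\{8\pi,8\pi N\}$. Since $M<8\pi(N+1)$, this proves (i).

*The atoms do not move.* Suppose that $m=8\pi N$. By continuity, $\nu(t)=8\pi\sum_j\delta_{\omega^ja(t)}$ for all $t$, and $a(0)=0$. Near a time where $a\ne0$, we may take $a\in H^1$ by (2.3).

The limit $v$ of the rescaled potentials satisfies $\tau v_t=\Delta v+\nu$, and $v_t$ is locally in $L^2_tL^2_x$ by (5.3). So near $a(t)$,

$$\big\|\nabla\big(v+4\log|x-a(t)|\big)\big\|_{L^4}\lesssim1+\|v_t\|_{L^2}.$$

Take a unit vector $\mathbf e$, a small fixed $r$, and $\varphi(x)=\chi(x/r)\,x\cdot\mathbf e/(|x|^2+\rho^2)$. Then

$$\frac d{dt}\int v\,\varphi(x-a)=\int v_t\,\varphi(x-a)-4\pi\,\mathbf e\cdot\dot a\,|\log\rho|+O\big(|\dot a|(1+\|v_t\|_{L^2})\big).$$

As $\rho\to0$, the integral on the left stays bounded and $\|\varphi\|_{L^2}\lesssim|\log\rho|^{1/2}$. Integrating in time and dividing by $|\log\rho|$, we see that $a$ is locally constant. Hence $a\equiv0$.

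Choosing $t_k'\in[t_k,t_k+r_k^2/2]$ with $\mathcal D(t_k')\lesssim r_k^{-2}$ gives (5.2).

**Step 2.** *The case where $\ell(t_k)\le r_k^{100}$ for some $t_k\uparrow T$, with $r_k=\sqrt{T-t_k}$.*

By Lemma 5.1, the mass outside $B_{Cr_k^{100}}$ is at most $m_1$ on $[T-\frac78r_k^2,T)$. By Lemma 2.1, $u$ and $\nabla v$ are bounded outside any disc centred at $0$. So $u(t)$ converges in $L^1$ outside such a disc, and $u(t)\rightharpoonup m\delta_{x=0}+u^*$ for some $m$.

The times at which $\mathcal D>1/\ell$ satisfy $-\dot\ell>1/\gamma$. Those after $t_k$ thus have measure at most $\gamma\ell(t_k)$. So there is $t_k'\in[t_k,t_k+r_k^2/2]$ with $\mathcal D\le1/\ell$. This time is slow, so $d(t_k')\le C_0\ell(t_k')$, and (5.2) holds. Lemma 3.3 at the scale $d(t_k')$ shows that $m\ge8\pi N$.

Rescale by $r_k$ at $(0,T)$. Off the origin, the solutions converge smoothly to a limit that vanishes at the final time. It vanishes identically, by the strong maximum principle. The flux through any fixed circle therefore tends to zero. Hence, for each $\eta>0$,

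$$\int_{B_{\eta r_k}}u(t)\to m\qquad\text{uniformly for }t\in[T-\tfrac12r_k^2,T).$$

Apply Lemma 5.2 on intervals of length $r_k^2/100A$, with $\rho=r_k^{50}$, $s_1=r_k^{20}$ and $R=\eta r_k$. It shows that $B_{2r_k^{10}}$ contains the mass $m-O(\eta^4)-o(1)$ at all times in $[T-\frac14r_k^2,T)$. If $m>8\pi N$, Lemma 5.3 gives $\frac14r_k^2\le Cr_k^5$, which is false. So $m=8\pi N$, and the solution is of type (K).

**Step 3.** *The $N$ solitons.* In case (K), rescale $u(t_k')$ by $d(t_k')$ and apply Lemma 3.3. The limit $\nu$ satisfies $\nu(B_1)\le\beta\le\nu(\bar B_1)$. It is thus atomic, has mass $8\pi N$, and is not supported at the origin. By symmetry,

$$\nu=8\pi\sum_{j=1}^N\delta_{\omega^ja},\qquad|a|=1. \tag{5.4}$$

Apply Lemma 3.2 on a small disc centred at $a$. By (3.4), the rescaled density is $o(1)$-close in $L^1$, on half of this disc, to a soliton whose scale tends to $0$ and whose centre tends to $a$. By symmetry the same holds at each $\omega^ja$.

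These $N$ solitons carry the whole singular mass $8\pi N$, and $u(t)\to u^*$ in $L^1$ away from the origin. Together with (5.2), this proves (iii). ∎

## 6. Proof of the main theorem

It remains to prove part (ii).

**Step 1.** *Types (C) and (P) are open.* Let $u$ be of one of these types, and let $u_n(0)\to u(0)$ in $\mathcal X_M$. There is $r_0>0$ such that $\int_{B_{2r_0}}u(t)\le9\pi$ for all $t<T$. Let $[0,T_n')$ be the largest interval of existence of $u_n$ on which $\int_{B_{r_0}}u_n\le10\pi$.

On this interval, every time with $C_0\ell_n\le r_0$ is fast. By (5.1), for $0\le t<t'<T_n'$ and every small $\ell_*$,

$$\ell_n(t)\gtrsim\min\big(\ell_n(0),\,r_0,\,\sqrt{T_n'-t}\big),\qquad\int_t^{t'}\sqrt{\mathcal D_n}\lesssim\sqrt{(t'-t)|\log\ell_*|}+\ell_*. \tag{6.1}$$

The second bound is obtained by treating $\{\ell_n>\ell_*\}$ and $\{\ell_n\le\ell_*\}$ separately. So the $u_n$ are equicontinuous for $\mathbf d$ on $[0,T_n')$. They also converge to $u$ on compact subintervals of $[0,T)$. It follows that, for every small $\eta>0$ and all large $n$,

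$$T_n'\ge\min(T_n,T+2\eta).$$

Suppose that $T_n\ge T+2\eta$ along a subsequence. Then (6.1) bounds $\mathcal F_n(T+\eta)$ from below. This contradicts Proposition 4.1, since $u$ has an atom of mass exactly $8\pi$ at time $T$. Hence $T_n\to T$ and $T_n'=T_n$. By equicontinuity, the final measures of $u_n$ converge to that of $u$.

If $u$ is of type (P), its final measure has no atom at $0$. So for large $n$ that of $u_n$ has no atom of mass $8\pi$ or more at $0$, and $u_n$ is of type (P).

If $u$ is of type (C), the atoms of $u_n$ converge to $0$, and their total mass is at most $10\pi<8\pi N$. So $u_n$ is of type (C).

**Step 2.** *Both types occur.* A radial solution cannot be of type (P). By (5.4) it cannot be of type (K). So all radial data in $\mathcal X_M$ are of type (C).

Next, let $\varphi\in C_c^\infty(B_1)$ be radial and nonnegative, with mass $M/N>8\pi$, and set

$$u_0^\eta(x)=\sum_{j=1}^N\frac1{\eta^2}\,\varphi\Big(\frac{x-\omega^j}\eta\Big).$$

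Its free energy is $\big(\frac{M^2}{4\pi N}-2M\big)\log\eta+O(1)$, so $\ell(0)\to0$ as $\eta\to0$. As long as $\int_{B_{1/2}}u\le\pi$, all times are fast, and $\mathbf d(u(t),u_0^\eta)\lesssim\ell(0)$ by (5.1). For small $\eta$, this keeps $\int_{B_{1/2}}u$ below $\pi/2$ up to the blowup time. The solution is therefore of type (P).

**Step 3.** *Conclusion.* By Proposition 5.5, every datum in $\mathcal X_M$ is of type (C), (P) or (K). A path joining a datum of type (C) to one of type (P) is connected, so it cannot be covered by the two disjoint open sets of Step 1. It therefore contains a datum of type (K).

Applying this to the segment between a radial datum in $C_c^\infty$ and $u_0^\eta$ gives a datum of type (K) in $C_c^\infty(\mathbb R^2)$. This completes the proof of Theorem 1.1. ∎
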